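\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Prescribed Green functions in free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\cG{\mathcal{G}}
\newcommand\cT{\mathcal{T}}
\newcommand\fm{\mathfrak{m}}
\newcommand\sE{\mathsf{E}}
\newcommand\sA{\mathsf{A}}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We determine which power series are Green functions of simple random walks on bipartite Cayley graphs of torsion-free groups, up to a free factor whose Green function is algebraic.
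The only constraints are convergence and a family of congruences.
The proof constructs groups whose return probabilities are prescribed exactly, at all times.
It follows that every finitely generated torsion-free group is a free factor of a group with an algebraic Green function.
This disproves the conjecture that only virtually free groups have an algebraic Green function, or cogrowth series.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Gamma$ be a group with a generating family $(x_1,\dots,x_r)$, which we call a \emph{marked group} of rank $r$.
The simple random walk on $\Gamma$ is driven by the law $\mu$ of a letter chosen uniformly among $x_1^{\pm1},\dots,x_r^{\pm1}$.
Its return probabilities are $\mu^{*n}(e)=c_n/(2r)^n$, where $c_n$ is the number of words of length $n$ that represent the identity $e$.
We normalize the \emph{Green function} as
$$G(z)=\sum_{n\geq0}c_nz^n,$$
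so that it coincides with the cogrowth series.
The marking is \emph{even} if $c_n=0$ for odd $n$, that is, if the Cayley graph is bipartite.

\medskip
A local limit theorem gives the asymptotics of $c_n$ and reflects the first singularity of $G$.
For non-elementary hyperbolic groups, this singularity is a square root \cite{Gouezel}.
Other types occur in free products of abelian groups \cite{CG}.
Dussaule, Peign\'e and Tapie \cite{DPT} found two more at a phase transition, leading to the corrections $n^{-5/3}$ and $n^{-3/2}(\log n)^{-1/2}$.
Two general questions lie behind such classification results.
Which functions $G$ occur, and what does the nature of $G$ say about $\Gamma$?

The function $G$ is rational if and only if $\Gamma$ is finite \cite{Kouksov}.
It is algebraic whenever $\Gamma$ is virtually free \cite{Aomoto}, \cite{WoessCF}.
The converse is a longstanding conjecture, recorded as open by Aggarwal, Elder and Rechnitzer \cite[Conjecture~1.2]{AER}, see also \cite{Bishop}.
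It is supported by the transcendence results of \cite{GP}, \cite{BM} and \cite{AER}.

We answer the first question up to a free factor, for torsion-free groups with even markings.
We then deduce that an algebraic Green function puts no restriction on the torsion-free subgroups of $\Gamma$.
The statements require two definitions.

\medskip
As in \cite[Chapter~9]{Woessbook}, define $\Phi$ by $G(z)=\Phi(zG(z))$.
For a free product, marked by the union of two markings, we have $\Phi=\Phi_1+\Phi_2-1$ by \cite[Theorem~9.19]{Woessbook}.
For $\Z$, we have $\Phi(t)=\sqrt{1+4t^2}$.
The \emph{defect} $E_\Gamma$ compares $\Gamma$ with the free group of the same rank:
\begin{equation}\label{defdefect}
\Phi(t)=1+r\big(\sqrt{1+4t^2}-1\big)+tE_\Gamma(t).
\end{equation}
The rank and the defect determine all return probabilities.
The defect is a convergent power series, it is algebraic if and only if $G$ is, and
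$$E_{\Gamma_1*\Gamma_2}=E_{\Gamma_1}+E_{\Gamma_2}.$$

We say that a series $E=\sum_{n\geq1}e_nt^{n-1}$ is \emph{arithmetic} if the $e_n$ are integers, vanish for odd $n$, and satisfy
\begin{equation}\label{congruence}
\sum_{d\mid n}\operatorname{M\ddot{o}b}(n/d)\,(d-1)\,e_d\equiv0\pmod{2n}\qquad\text{for all }n,
\end{equation}
where $\operatorname{M\ddot{o}b}$ is the M\"obius function.
An example is $E_{\Z^2}=8t^3-24t^5-8t^7+\cdots$.

\begin{theorem}\label{mainstable}
For a power series $E$, the following are equivalent.
\begin{enumerate}
\item The series $E$ is arithmetic and has a positive radius of convergence.
\item There are torsion-free even marked groups $\Gamma_1,\Gamma_2$ with $E=E_{\Gamma_1}-E_{\Gamma_2}$.
\item There are such groups, and the Green function of $\Gamma_2$ is algebraic.
\end{enumerate}
\end{theorem}

This follows from a statement with no auxiliary factor, which describes all the defects in a neighborhood of a suitable algebraic series.

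\begin{theorem}\label{mainlocal}
There exists $n_0$ such that for every $C_*>0$, there are an integer $r$ and an algebraic series $E^*$ with the following property.
Let $E=\sum_{n\geq n_0}e_nt^{n-1}$, with $|e_n|\leq C_*^n$.
Then $E^*+E$ is the defect of a torsion-free even marked group of rank $r$ if and only if $E$ is arithmetic.
In that case, the group can be chosen to contain $\Z^2$.
\end{theorem}

The case $E=0$ already contradicts the conjecture. More generally, the contribution of any torsion-free group can be cancelled exactly.

\begin{corollary}\label{coralgebraic}
Every finitely generated torsion-free group is a free factor of a torsion-free marked group whose Green function is algebraic.
Every countable torsion-free group embeds in such a group.
\end{corollary}

In the opposite direction, Green functions are as varied as convergent series with integer coefficients.

\begin{corollary}\label{coruniversal}
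For every convergent series $Y\in1+4v^4\Z[[v^2]]$, there are a marked group and a change of variable $v=v(z)$ such that the fields $\C(z,G(z))$ and $\C(v,Y'(v)/Y(v))$ have the same algebraic closure.
\end{corollary}

The groups we construct are not finitely presented, and we do not settle the conjecture for finitely presented groups.
We do not treat torsion or markings that are not even, and we make no claim about new local limit exponents.

Among earlier flexibility results, Garrabrant and Pak \cite{GP} built a marked linear group whose Green function is not D-finite.
Grigorchuk, Nagnibeda and P\'erez \cite{GNP} built uncountably many Cayley graphs with the same spectrum, as a set.
Our expansions use the moment-cumulant formalism of free probability \cite{NS} and a formula of Speicher and Wysocza\'nski \cite{SW}.
The idea of paying for overlaps of relators by their probability comes from random groups \cite{Ollivier}.
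The integrality of the zeta function used in Section~\ref{Sectiondefects} is classical, see \cite{Kontsevich} for free groups.

\medskip
The paper is organized as follows.
In Section~\ref{Sectiondefects}, we show that the congruences are necessary and we reduce everything to Theorem~\ref{mainlocal}.
In Section~\ref{Sectiongroups}, we introduce groups in which a relator of length $n$ increases $c_n$ by exactly $2n$.

The plan is to add, for each $n$, the number of relators needed to reach the prescribed value of $c_n$.
The difficulty is that this number must never be negative, although the shorter relators already create almost all the required closed paths.
In Section~\ref{Sectionestimates}, we find a variable $w$ in which the defect is close to the generating function of the relators.
This requires estimates for the continuation of $G$ far beyond the spectral radius.
In Section~\ref{Sectionprescribing}, we design $E^*$ so that its coefficients in the variable $w$ are positive, and we carry out the induction.

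\section{Characterization of defects in free products}\label{Sectiondefects}

Set $\varphi(u)=u/(1-u^2)$ and $R(t)=(\sqrt{1+4t^2}-1)/t$, so that $R(\varphi(u))=2u$.
With $t=zG(z)$, Equation~(\ref{defdefect}) reads
\begin{equation}\label{Rtransform}
\frac1z=\frac1t+rR(t)+E(t).
\end{equation}
Given $r$, this associates a sequence $(c_n)$ with any series $E$.
The correspondence is triangular: $c_n-e_n$ is a polynomial with integer coefficients in the $e_m$, $m<n$.

Write $(n-1)e_n=\sum_{d\mid n}2d\,p_d$. Then~(\ref{congruence}) says that the $p_d$ are integers, and
$$\Delta_E(t):=\exp\left(\frac12\int_0^txE'(x)\,dx\right)=\prod_{d\geq1}(1-t^d)^{-p_d}.$$
So an odd series with integer coefficients is arithmetic if and only if $\Delta_E\in\Z[[t]]$.
Arithmetic series form an additive group.
Their coefficients are divisible by 4, since $p_d=0$ for odd $d$.
For even $n$, the integer $n-1$ is invertible modulo $2n$, so~(\ref{congruence}) selects exactly one class modulo $2n$ for $e_n$, given the previous coefficients.
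In particular, the first non-zero coefficient $e_n$ of an arithmetic series is divisible by $2n$.
We will also use the elementary fact that $(1+m^2x)^{1/m}\in\Z[[x]]$ for every integer $m\geq1$.

\begin{lemma}\label{necessary}
The defect of a torsion-free even marked group is arithmetic.
\end{lemma}

\begin{proof}
For any $E$, set $Z_E=\exp\sum_{n\geq1}c_nz^n/n$.
By~(\ref{Rtransform}), we have $d\log Z_E=d\log(t/z)-t\,d(rR+E)$, hence
$$Z_E=\frac tz\,(1-u^2)^r\,\Delta_E(t)^{-2},\qquad t=\varphi(u).$$
If $E$ is arithmetic, then $t/z$ and $u$ are congruent modulo 4 to their values for $E=0$. Therefore
\begin{equation}\label{square}
(Z_E/Z_0)^{1/2}\in\Z[[z]].
\end{equation}

Now let $E=E_\Gamma$. This is an odd series with integer coefficients.
As $\Gamma$ is torsion-free, a word is trivial if and only if its primitive root is.
Thus $Z_E/Z_0=\prod_W(1-z^{|W|})^{-1}$, where $W$ runs over the primitive cyclic words that are trivial in $\Gamma$ but not in the free group.
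Inversion acts on these words without fixed point, because a non-trivial element of a free group is not conjugate to its inverse.
So~(\ref{square}) holds for $E$ as well.

Assume that $E$ satisfies~(\ref{congruence}) below the index $n$, and choose an arithmetic series $\tilde E$ that agrees with $E$ below this index.
Then $(Z_E/Z_{\tilde E})^{1/2}=1+\frac{e_n-\tilde e_n}{2n}z^n+\cdots$ has integer coefficients.
So $E$ satisfies~(\ref{congruence}) at $n$.
\end{proof}

\begin{lemma}\label{examples}
Let $D\geq1$ be an integer and let $Y\in1+4D^2v^4\Z[[v^2]]$. Define two series $u,v$ in $t$ by
$$t=\varphi(u)=\varphi(v)+Y'(v)/Y(v).$$
Then $E=2(v-u)/D$ is arithmetic.
\end{lemma}

\begin{proof}
The series $u$ and $v$ are odd, have integer coefficients, and are congruent modulo $4D^2$.
Since $\varphi(u)\,du=-\frac12d\log(1-u^2)$, we get
$$\Delta_E=\left(\frac{1-u^2}{1-v^2}\right)^{1/(2D)}Y(v)^{1/D}\in\Z[[t]].\qedhere$$
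\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainstable}, assuming Theorem~\ref{mainlocal}]
Clearly (3) implies (2), and (2) implies (1) by Lemma~\ref{necessary}. Assume (1).
For even $n$, the marked group $\Pi_n=\langle x_1,\dots,x_n\mid x_1\cdots x_n\rangle$ is free, so its defect is algebraic.
Its shortest non-empty reduced relations are the $2n$ cyclic shifts of the relator and of its inverse, so $E_{\Pi_n}=2nt^{n-1}+\cdots$.
Subtracting from $E$ integer multiples of $E_{\Pi_2},E_{\Pi_4},\dots$ in turn, we find finite free products $H_+,H_-$ of the groups $\Pi_n$ such that
$$\tilde E=E+E_{H_-}-E_{H_+}$$
has no coefficient of index less than $n_0$.
This series is arithmetic and convergent.
Theorem~\ref{mainlocal} gives groups $H_1,H_2$ with defects $E^*+\tilde E$ and $E^*$.
Take $\Gamma_1=H_+*H_1$ and $\Gamma_2=H_-*H_2$.
\end{proof}

\begin{proof}[Proof of the corollaries]
Let $H$ be torsion-free and generated by $x_1,\dots,x_d$.
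The marking $(y,x_1y,\dots,x_dy)$ of $H'=H*\langle y\rangle$ is even.
Apply Theorem~\ref{mainstable} to $-E_{H'}$. Then $H'*\Gamma_1$ has the algebraic defect $E_{\Gamma_2}$.
Moreover, every countable torsion-free group embeds in a torsion-free group with two generators \cite{HNN}.
This proves Corollary~\ref{coralgebraic}.

For Corollary~\ref{coruniversal}, apply Theorem~\ref{mainstable} to the series of Lemma~\ref{examples} with $D=1$.
Then $E_{\Gamma_1}-2v$ is an algebraic function of $t$, so both fields have the same algebraic closure as $\C(t,v)$.
\end{proof}

\section{A family of groups with commuting lamps}\label{Sectiongroups}

\subsection{The construction}
Let $L$ be a large odd integer and set $\beta=L^{96}$.
Let $F_0$ be free of rank $r_0=(\beta+1)/2$.
Let $F_1$ be free of rank $r_1$, with basis $\{a,b\}\cup\Theta$, where
$$\Theta=\{1,\dots,2\beta\}\times\{0,\dots,7\}\times\{1,2\}.$$
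We denote by $\cT$ the Cayley tree of $B=F_0*F_1$.
Letters and edges coming from $F_0$ are \emph{ordinary}, and those coming from $F_1$ are \emph{markers}.
For a word, a path or a finite set of edges $J$, we write $|J|_0$ and $|J|_1$ for the number of each kind, and $|J|$ for their sum.

Given $\theta=(\,\cdot\,,j,i)\in\Theta$, $k\geq0$ and $p_1,p_2\in F_0$, consider the reduced words
$$q=\theta\,b^k\,(p_1ap_1^{-1})\,b\,(p_2ap_2^{-1})\,b\,(p_2ap_2^{-1})\,b,\qquad h=q^8b^j.$$
The word $q$ determines all the parameters.
We set $i(h)=i$ and $n(h)=4|h|+2+2i$.
A \emph{family} is the set of all words $h$ with given $\theta$, $k$, $|p_1|$ and $|p_2|$.
For a set $U$ of such words, we define
$$\Gamma(U)=\big\langle B,\ell_0,\ell_1,\ell_2\ \big|\ [\ell_0,h\ell_{i(h)}h^{-1}],\ h\in U\big\rangle.$$
We mark this group by the basis of $B$ together with $\ell_0$, $\ell_1$ and $\ell_2b$.
The rank is $r=r_0+r_1+3$. In this marking, the relator of $h$ has the even length $n(h)$.

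The group $\Gamma(U)$ is the semi-direct product of a right-angled Artin group by $B$.
The generators of this Artin group are the \emph{lamps} $(y,i)=y\ell_iy^{-1}$, for $y\in B$, and $(y,0)$ commutes with $(yh,i(h))$ for $h\in U$.
We call $y$ the \emph{position} of the lamp $(y,i)$, and we call the segment $[y,yh]$ of $\cT$ a \emph{link}.
In particular, $\Gamma(U)$ is torsion-free, and it contains $\Z^2$ if $U$ is not empty.

\begin{lemma}\label{digits}
Let $n\geq2000$ be even and let $N$ be an integer with $L^{4n/5}\leq N\leq L^{6n/5}$.
There is a union of families, consisting of exactly $N$ words $h$, all with $n(h)=n$, such that $\sum_hL^{2|h|_1}\leq L^{230}N$.
\end{lemma}

\begin{proof}
The value of $n$ determines $i$, $j$ and $m=k+2|p_1|+4|p_2|$, with $0\leq n-32m\leq258$.
For each $l$ from 0 to $\lfloor m/2\rfloor$, we choose lengths with $|p_1|+|p_2|=l$.
If $l\leq m/4$, we take $|p_2|=l$, so that $k=m-4l$.
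Otherwise we take $|p_2|=\lfloor m/2\rfloor-l$, so that $k\leq1$.
The corresponding families have between $\beta^l$ and $2\beta^l$ elements, exactly one element if $l=0$, and at least $N$ elements if $l=\lfloor m/2\rfloor$.
The greedy expansion of $N$ thus uses at most $2\beta$ families for each $l$. We distinguish them by the first coordinate of $\theta$.

We have $|h|_1\leq8k+63$. So the words with $k\leq1$ contribute at most $L^{142}N$ to the sum.
The others contribute at most
$$\sum_{l\leq m/4}4\beta^{l+1}L^{16(m-4l)+126}\leq8L^{222+24m}\leq8L^{222}N.\qedhere$$
\end{proof}

\subsection{Counting closed paths}
Consider a word in the generators of a right-angled Artin group and their inverses.
A partition $\pi$ of its letters is \emph{admissible} if
\begin{itemize}
\item each block consists of an even number of occurrences of a single generator, with alternating signs;
\item whenever two blocks cross, their generators are distinct and commute.
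\end{itemize}
Let $\kappa_\pi$ be the product over the blocks of $(-1)^{m-1}\mathrm{Cat}_{m-1}$, where $2m$ is the size of the block and $\mathrm{Cat}$ denotes the Catalan numbers.
By \cite[Proposition~4.2, Theorem~5.2]{SW} and the formula for the free cumulants of a Haar unitary \cite[Proposition~15.1]{NS},
\begin{equation}\label{SWformula}
\sum_{\pi\text{ admissible}}\kappa_\pi=\begin{cases}1&\text{if the word is trivial,}\\0&\text{otherwise.}\end{cases}
\end{equation}
For a word of length $n$, we have $|\kappa_\pi|\leq2^n$. Also, $R(t)=\sum_{m\geq1}2(-1)^{m-1}\mathrm{Cat}_{m-1}t^{2m-1}$.

A word in the marking of $\Gamma(U)$ projects to a path in $\cT$.
We call its letters $\ell_0^{\pm1}$, $\ell_1^{\pm1}$ and $(\ell_2b)^{\pm1}$ \emph{lamp steps}. Each of them reads one lamp with a sign.
A step reading $(y,0)$ or $(y,1)$ stays at $y$, and a step reading $(y,2)$ crosses the edge $[y,yb]$.
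The word is trivial if and only if the path is closed and the word in the lamps is trivial.

\begin{lemma}\label{counting}
Let $U'$ be a finite set of words with $n(h)=n$, and assume that $n(h)<n$ for all $h\in U$. Then
$$E_{\Gamma(U\cup U')}=E_{\Gamma(U)}+2n|U'|\,t^{n-1}+O(t^n).$$
\end{lemma}

\begin{proof}
Let $W$ be trivial in $\Gamma(U\cup U')$ but not in $\Gamma(U)$.
By~(\ref{SWformula}), it has an admissible partition in which two blocks with lamps $(y,0)$ and $(yh,i)$ cross, for some $h\in U'$.
So its path visits $y,yh,y,yh$ in cyclic order and crosses the link four times.
If $i=2$, it also crosses four times the edge $[yh,yhb]$, which is not in the link.
Hence $|W|\geq n$.

If $|W|=n$, then $W$ is cyclically reduced, by minimality, and has no other steps than those just counted.
So $W$ is a cyclic shift of the relator of $h$ or of its inverse.
Conversely, these shifts are non-trivial in $\Gamma(U)$. They are pairwise distinct, as one sees by reading them from their unique letter $\ell_0$.
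We conclude by triangularity.
\end{proof}

\subsection{Two expansions of the Green function}\label{expansions}
Let $U$ be a finite union of families.
Two blocks of a partition lie in the same \emph{component} if they are joined by a chain of crossing blocks.
The components form a non-crossing partition.
We introduce a formal variable $\xi$ and define, for $x\in B$,
$$\cG(x)=\sum_Wz^{|W|+1}\sum_\pi\kappa_\pi\,\xi^{\#\{\text{components of }\pi\text{ with at least two blocks}\}}.$$
Here $W$ runs over the words whose path goes from $e$ to $x$, and $\pi$ runs over the admissible partitions of their lamp steps.
Set $t=\cG(e)$ and define $E$ by~(\ref{Rtransform}).
For $\xi=1$, we get $E=E_{\Gamma(U)}(t)$. For $\xi=0$, we get the free group and $E=0$.
Functions on $B$ are also viewed as functions of oriented segments of $\cT$, by left invariance.

\medskip
A \emph{lamp diagram} is a sequence of lamp steps, placed in $\cT$, with an admissible partition that has one component and at least two blocks.
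The segments joining consecutive steps are its \emph{gaps}.
Its weight is $\kappa_\pi$ times the product of the values of $\cG$ on the gaps.
Let $\Sigma(J)$ be the total weight of the lamp diagrams going from the origin of the segment $J$ to its end.

A word with an admissible partition is a concatenation of letters of $B$ and of outermost components.
Between two consecutive steps of such a component stands an arbitrary word with its own admissible partition.
Summing over these inner words produces one factor $\cG$ per gap.
The components with one block contribute $R(t)$ for each of the three kinds of lamps.
Thus, in the convolution algebra of $B$,
\begin{equation}\label{Dyson1}
\cG=\big(z^{-1}-3R(t)-\sA_0-\sA_1-\xi\Sigma\big)^{-1},
\end{equation}
where $\sA_i$ is the sum of the generators of $F_i$ and of their inverses.

\medskip
We now repeat this argument inside $B$.
The kernel of $B\to F_0$ is freely generated by the conjugates of the markers by the elements of $F_0$, so~(\ref{SWformula}) applies to it.
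Expand~(\ref{Dyson1}) as a sum over paths made of ordinary steps, marker steps of weight 1, and \emph{jumps} along segments $J$, of weight $\xi\Sigma(J)$.
We partition the markers crossed by these steps.
Admissible partitions are now non-crossing.
Between two consecutive markers of a block, the word in the kernel is trivial. So all the markers of a block are the same edge of $\cT$.

Two steps are \emph{joined} if they contain markers of the same block.
This relation generates a non-crossing partition of the steps, because each step is an interval in the sequence of markers.
A \emph{marker diagram} is a sequence of marker steps and jumps, with gaps labeled by elements of $F_0$, and with an admissible partition that connects all its steps.
Its weight is the product of $\kappa_\pi$, of the weights of the steps, and of the values on the gaps of $g=\cG|_{F_0}$.
As before, in the convolution algebra of $F_0$,
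\begin{equation}\label{Dyson2}
g=\big(z^{-1}-(r_1+3)R(t)-\sA_0-\sigma\big)^{-1},
\end{equation}
where $\sigma(y)$ is the total weight of the marker diagrams from $e$ to $y$ that contain a jump.

We can also close a path from $e$ to $x$ by a distinguished step $J_0=[x,e]$ of weight 1, and sum over everything except the class of $J_0$.
This shows that $\cG(x)$ is the total weight of the \emph{closed} marker diagrams $(J_0,J_1,\dots,J_n)$. These have $n+1$ gaps, the last one going back to $x$.

\medskip
Clearly $\cG(x)=O(z^{|x|+1})$, so all these sums converge as formal series.
In a lamp diagram, each edge of the convex hull of the positions separates two crossing blocks.
If the diagram contributes to $\Sigma(J)$, the gaps therefore cross each ordinary edge of $J$ at least three times. So $\Sigma(J)=O(z^{3|J|_0})$.
In a marker diagram from $e$ to $y$, the union of the steps is connected, so the jumps cover $[e,y]$. Hence $\sigma(y)=O(z^{3|y|})$.

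An automorphism of the Cayley tree of $F_0$ that fixes $e$ permutes the above basis of the kernel of $B\to F_0$.
It thus extends to an automorphism of $\cT$ that preserves the labels of the markers.
This extension maps the links of each family to links of the same family.
Consequently, $g$ and $\sigma$ are radial.

Fix a ray from $e$ in $F_0$, and let $l(y)$ be the length of its intersection with $[e,y]$.
Set $\hat\sigma(w)=\sum_y\sigma(y)w^{|y|-2l(y)}$, which does not depend on the ray.
Since $\sigma(y)=O(z^{3|y|})$, the equation
\begin{equation}\label{defw}
z^{-1}=w^{-1}+\beta w+\hat\sigma(w)+(r_1+3)R(t)
\end{equation}
defines a unique series $w=z+\cdots$ with coefficients in $\mathbb Q[\xi]$.
The series $\cG(x)$ has the parity of $|x|+1$, so $w$ and $t$ are odd.
From now on, we use $w$ as the variable.

\section{Estimates beyond the spectral radius}\label{Sectionestimates}

\subsection{The main estimate}
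Let $n_0$ be a large multiple of 8 and set $\epsilon=L^{-n_0/8}$.
The letter $A$ denotes absolute constants, and $n_0$ is chosen large with respect to them.
The letter $C$ denotes constants that may depend on $n_0$ and $C_*$, but not on $L$, on $U$ or on the weight $M$ below.
Finally, $L$ is large with respect to all of these, and $o(1)$ refers to $L\to\infty$.

We write $f\preceq f'$ for coefficientwise inequality. The series $|f|$ is obtained by taking the absolute values of the coefficients.
A \emph{weight} is a series $M=\sum M_kw^k$ such that
$$M_0=1,\qquad M^2\preceq C_0M,\qquad L/C_0\leq M_{k+1}/M_k\leq C_0L.$$
Here $C_0$ is an absolute constant, fixed in Lemma~\ref{newweight}.
Set $\|f\|=\sup_k|f_k|/M_k$. For $j\geq0$, we have
$$\|w^jf\|\leq(C_0/L)^j\|f\|,\qquad\|w^{-j}f\|\leq(C_0L)^j\|f\|,$$
the latter when $w^j$ divides $f$.
We will bound iterated sums by repeated use of
\begin{equation}\label{Schur}
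\Big\|\sum_\alpha|f_\alpha f'_\alpha|\Big\|\leq C_0\,\Big\|\sum_\alpha|f_\alpha|\Big\|\,\sup_\alpha\|f'_\alpha\|.
\end{equation}

\begin{proposition}\label{mainestimate}
There is an absolute integer $A$ with the following property.
Let $M$ be a weight and let $U$ be a finite union of families, with $n(h)\geq n_0$ for all $h\in U$. Assume that for all $n$,
\begin{equation}\label{sparse}
\sum_{n(h)=n}nL^{2|h|_1}\leq L^{230}\epsilon M_n.
\end{equation}
Set $\mathcal N=\sum_{h\in U}2n(h)w^{n(h)-1}$. Then there is an odd series $t(w)=w+\cdots$ such that
$$\|t(w)-\varphi(w)\|\leq L^A\epsilon,\qquad\big\|E_{\Gamma(U)}(t(w))-\mathcal N\big\|\leq CL^{-1}\|\mathcal N\|+L^A\epsilon^2.$$
\end{proposition}

The rest of this section proves this proposition. We set $\tau=L^{-3/4}$, $K=128$ and
$$\omega(J)=w^{|J|_0}\tau^{|J|_1},\qquad\Omega(J)=\omega(J)^4K^{|J|_1}.$$
By a \emph{monomial}, we mean $cw^j$ with $0\leq c\leq1$ and $j\geq0$. Monomials have norm at most 1.

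\subsection{Overlaps of links}
A subword of $h^{\pm1}$ is \emph{long} if it contains two letters of $\Theta^{\pm1}$, and \emph{short} otherwise.
A long subword contains $q^{\pm1}$, so it determines $h^{\pm1}$.
A short subword of $h$ lies in $qqb^j$. So it contains at most $|h|_1/4+7$ markers, and at most eight copies of each letter of $p_1$ or $p_2$.

\begin{lemma}\label{overlaps}
Let $o$ be a vertex of $\cT$, let $X$ be a union of at most six segments starting at $o$, and let $\gamma$ be any segment. With $I$ running over links,
\begin{gather}
\Big\|\sum_{I\ni o,\ I\cap X\text{ short}}\Omega(I)\,\omega(I\cap X)^{-4}\Big\|\leq L^A\epsilon,\label{short}\\
\Big\|\sum_{o\text{ is an endpoint of }I}\Omega(I\setminus X)\Big\|\leq7,\label{onesided}\\
\Big\|\sum_{I\ni o}\Omega(I)\,\omega(I\cap\gamma)^{-2}\Big\|\leq L^A\epsilon.\label{twosided}
\end{gather}
\end{lemma}

\begin{proof}
Fix a family and one of the $|h|+1\leq n(h)$ possible places of $o$ in $I$.
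Suppose that $I\cap X$ is short and has $l$ ordinary edges.
There are at most $36(l+1)$ ways to distribute them on the two sides of $o$ and to choose the segments of $X$ that they follow.
Each choice prescribes at least $l/8$ letters of $p_1$ and $p_2$. This holds for a proportion at most $\beta^{-l/8}=L^{-12l}$ of the family.

If $|h|_1=m$, the corresponding term is at most $w^{4|h|_0-4l}\tau^{3m-28}K^m$, and $n(h)-4|h|_0\leq4m+6$.
By~(\ref{sparse}), the words with $|h|_1=m$ satisfy $\|\sum n(h)w^{n(h)}\|\leq L^{230-2m}\epsilon$.
So the left-hand side of~(\ref{short}) is at most
$$\sum_{l,m}72(l+1)L^{-12l}\,\tau^{3m-28}K^m\,(C_0L)^{4l+4m+6}\,L^{230-2m}\epsilon.$$
The exponent of $L$ is $257-8l-m/4$, which proves~(\ref{short}).

At most six links with endpoint $o$ have a long intersection with $X$, and each contributes a monomial to~(\ref{onesided}).
The other links are handled by~(\ref{short}).

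For~(\ref{twosided}), let $X$ be the union of the segments from $o$ to the two ends of $\gamma$, so that $\gamma\subset X$.
The links with $I\cap X$ short are again handled by~(\ref{short}).
Any other link is determined by $I\cap X$, by its orientation and by the place of $o$. So there are at most $Cm^3$ of them with $|I|=m$.
Each contributes a term of norm at most $(CL^{-3/2})^m$.
As $m\geq(n_0-6)/4$, their total is at most $\epsilon$.
\end{proof}

\subsection{Bounds for the diagrams}
For a series in $w$ and $\xi$, we define $|f|$ by taking the absolute values of all coefficients and then setting $\xi=\xi_0$. We put $\|f\|=\|\,|f|\,\|$.

\begin{lemma}\label{apriori}
There is an absolute constant $A'$ such that for $\xi_0=L^{-A'}/\epsilon$, the following hold.
\begin{itemize}
\item[(a)] For all $y\in F_0$, $\|g(y)/w^{|y|}\|\leq4C_0/L$.
\item[(b)] For all $x\in B$, $\|\cG(x)/\omega(x)\|\leq C/L$.
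\item[(c)] For every vertex $o$ and every segment $\gamma$, summing over oriented segments $J$,
$$\Big\|\sum_{J\ni o}|\Sigma(J)|\,\omega(J)\,K^{|J|_1}\,\omega(J\cap\gamma)^{-2}\Big\|\leq L^A\epsilon.$$
\item[(d)] $\big\|\sum_{y\in F_0}(|y|+1)\,|\sigma(y)|\,w^{|y|}\big\|\leq L^{-100}$.
\end{itemize}
\end{lemma}

\begin{proof}
We prove four implications, and then close the argument by induction on the degree in $\xi$.

\medskip
\emph{Step 1: (b) implies (c).}
Consider a lamp diagram with $n$ steps that contributes to $\Sigma(J)$, with $o\in J$.
Its \emph{type} is its sequence of letters together with its partition.
The blocks with lamps $(y,0)$ do not cross each other, and neither do the remaining blocks.
So the sum of $|\kappa_\pi|$ over all types is at most $6^n4^n2^n=48^n$.
Given its type, the diagram is determined by the positions of its blocks.

For a set of blocks, let $H$ be the convex hull of their positions.
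Let $P$ be the closed path that joins by geodesics the positions of their steps, in order. Set
$$V=\omega(P)\,K^{|H|_1}\,\omega(H\cap\gamma)^{-2}.$$
First take the set of all blocks.
The closed path formed by the steps, the gaps and $J$ crosses each edge at least as often as $P$ does.
The steps contain at most $n$ edges, all of them markers. The segment $J$ lies in $H$, except possibly for two $b$-edges.
By (b), the diagram contributes to (c) the term $|\kappa_\pi|V$ times a series of norm at most
$$(C/L)^{n-1}\tau^{-n}(K\tau^{-2})^2\leq L^4(CL^{-1/4})^n.$$

The hull $H$ contains $o$ or $ob^{-1}$, and it is the union of the links between crossing blocks.
Choose two crossing blocks whose link $I$ contains one of these two vertices. There are at most $n^2$ choices.
Order the other blocks so that each one crosses an earlier block.
For the first two blocks, $V$ is $\Omega(I)\omega(I\cap\gamma)^{-2}$ times a monomial.
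By~(\ref{twosided}), the sum over their positions has norm at most $L^A\epsilon$.

Now add a block at $y'$ that crosses an earlier block at $y$, and let $I$ be the link between $y$ and $y'$.
Two of its steps are inserted in two different geodesics of $P$.
Let $X$ be the union of the segments from $y$ to the four ends of these geodesics and to the two ends of $\gamma$.
We examine how $V$ changes, edge by edge.
\begin{itemize}
\item An edge of $I\setminus X$ gains at least four crossings and is not in $\gamma$.
\item An edge of $I\cap X$ that was not in $H$ also gains at least four crossings. It multiplies $V$ by a monomial, since $K\tau^2\leq1$.
\item No other edge enters the hull, and no edge loses crossings.
\end{itemize}
So $V$ is multiplied by $\Omega(I\setminus X)$ and by a monomial.
By~(\ref{onesided}) and~(\ref{Schur}), summing over $y'$ costs a factor $C$.
The sum in (c) thus has norm at most $L^A\epsilon\sum_nn^2(CL^{-1/4})^n$, which proves (c).
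The exponent $A$ obtained here does not depend on $\xi_0$. We set $A'=A+101$.

\medskip
\emph{Step 2: (a) and (c) imply (b).}
Consider a closed marker diagram $(J_0,\dots,J_n)$ with $J_0=[x,e]$.
Its type is now its partition together with the numbers $k_i=|J_i|_1$.
A block has at least two markers, and at most one of them is in $J_0$. So $k_0\leq k_1+\dots+k_n$.
For given $k_i$, the sum of $|\kappa_\pi|$ is therefore at most $64^{k_1+\dots+k_n}$.

For a set of steps, let $P$ be the closed path that runs through them in order, joining them by geodesics.
Write $\mathrm{wt}(J)$ for the weight of a step.
By (a), the weight of the diagram is
$$\kappa_\pi\,\omega(x)^{-1}\,\omega(P)\prod_{i=1}^n\frac{\mathrm{wt}(J_i)}{\omega(J_i)}$$
times a series of norm at most $(C/L)^{n+1}$.

Start with $J_0$ alone, for which $\omega(P)=\omega(x)^2$.
Insert the other steps one by one, each being joined to an earlier one.
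Given the type, the new step $J$ must then contain a known marker edge.
If $J$ is inserted in the geodesic $\gamma$ of $P$, the edges of $J\setminus\gamma$ gain at least two crossings, and no edge loses any.
So up to a monomial, $J$ brings the factor
$$\mathrm{wt}(J)\,\omega(J)^{-1}\omega(J\setminus\gamma)^2=\mathrm{wt}(J)\,\omega(J)\,\omega(J\cap\gamma)^{-2}.$$
The two marker steps along the known edge contribute at most $2\tau^{-1}$.
By (c), the jumps with $k$ markers contribute at most $K^{-k}\xi_0L^A\epsilon\leq K^{-k}$ in norm.
Since $K=2\cdot64$, we can sum over the $k_i$, and we get
$$\|\cG(x)/\omega(x)\|\leq\sum_{n\geq0}(C/L)^{n+1}(C\tau^{-1})^n\leq C/L.$$

\medskip
\emph{Step 3: (a) and (c) imply (d).}
Take a marker diagram with $n$ steps that contributes to $\sigma(y)$, and close it by the segment $[y,e]$.
This accounts for the factor $w^{|y|}$.
As the jumps cover $[e,y]$, we can bound $|y|+1$ by the sum of $|J|+1$ over the jumps.
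So we distinguish one jump $J$, in at most $n$ ways, and we translate the diagram so that $J$ starts at $e$.
By (c) with $\gamma=\{o\}$,
$$\Big\|\sum_{x\in B}(|x|+1)\,|\xi\Sigma(x)|\,\omega(x)K^{|x|_1}\Big\|\leq\xi_0L^A\epsilon=L^{-101}.$$
We insert the other $n-1$ steps as in Step~2. Together with the $n-1$ gaps, they cost $(CL^{-1/4})^{n-1}$.
Summing over $n$ gives (d).

\medskip
\emph{Step 4: (d) and (a) imply a sharper form of (a).}
The inverse of $w^{-1}+\beta w-\sA_0$ is the function $g_w(y)=\varphi(w)w^{|y|}$.
By~(\ref{Dyson2}) and~(\ref{defw}),
$$g=g_w-Q*g,\qquad Q(x)=\varphi(w)\sum_y\sigma(y)\big(w^{|x|+|y|-2l(y)}-w^{|x^{-1}y|}\big),$$
where we choose the ray that defines $l$ to pass through $x$.
The term of index $y$ vanishes unless $l(y)>|x|$.
On any sphere, the proportion of points $y$ with $l(y)\geq l$ is at most $\beta^{-l}$.
Set $\sigma_m=\sum_{|y|=m}\sigma(y)w^m$, which is divisible by $w^{4m}$.
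The sphere of radius $d$ has at most $2\beta^d$ points, so
$$\sum_{|x|=d}|Q(x)|\,w^d\preceq4\varphi(w)\sum_{m>d}|\sigma_m|\sum_{i=0}^{m-d}(\beta w^2)^{-i}.$$
Similarly, for any $y$, the average of $w^{|x^{-1}y|-|y|}$ over $|x|=d$ is at most $w^d\sum_{i=0}^d(\beta w^2)^{-i}$.
As $Q$ is radial, we obtain
$$\sum_x|Q(x)|\,w^{|x^{-1}y|-|y|}\preceq4\varphi(w)\sum_mm|\sigma_m|\sum_{i=0}^m(i+1)(\beta w^2)^{-i}.$$
Since $(C_0L)^2/\beta\leq1/2$, the right-hand side has norm at most $CL^{-100}$, by (d). Hence
\begin{equation}\label{sharpa}
\|g(y)/w^{|y|}-\varphi(w)\|\leq CL^{-100}.
\end{equation}
This implies (a), because $\|\varphi(w)\|\leq2C_0/L$.

\medskip
All four steps remain valid for truncations in $\xi$.
Assume (a) and (b) for the terms of degree less than $j$ in $\xi$, which is vacuous if $j=0$.
Step~1 gives (c) for the same degrees.
Every diagram of $\sigma$ contains a factor $\xi\Sigma$, so Step~3 gives (d) up to degree $j$.
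The function $Q$ is divisible by $\xi$, so Step~4 gives (a) up to degree $j$.
Then Step~2 gives (b) up to degree $j$.
The constants do not depend on $j$, which concludes the proof.
\end{proof}

\subsection{The linear term}
We now prove Proposition~\ref{mainestimate}.
Set $t_0=\varphi(w)$. The series $t-t_0=-(Q*g)(e)$ is divisible by $w^2$, and its norm is at most $CL^{-100}$ by~(\ref{sharpa}).
As in Step~4, $\|\hat\sigma(w)\|\leq CL^{-100}$.
Since $w^{-1}+\beta w=1/t_0+r_0R(t_0)$, Equation~(\ref{defw}) gives
$$E=\hat\sigma(w)+\frac{t-t_0}{t\,t_0}+r_0\big(R(t_0)-R(t)\big).$$
Hence $\|E\|\leq C\beta L^{-100}\leq1$.
Both $t-t_0$ and $E$ vanish at $\xi=0$. Let $E^{(1)}$ be the coefficient of $\xi$ in $E$.
Setting $\xi=1$, we get
\begin{equation}\label{Taylor}
\|t-t_0\|\leq\xi_0^{-1}=L^{A'}\epsilon,\qquad\|E_{\Gamma(U)}(t)-E^{(1)}\|\leq\xi_0^{-2}=L^{2A'}\epsilon^2.
\end{equation}

It remains to compute $E^{(1)}$. As $E$ vanishes at $\xi=0$, we can do this at fixed $t$.
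Let $\Sigma_0$ be the value of $\Sigma$ at $\xi=0$, where $\cG(x)=t_0w^{|x|}$.
Set $\lambda=z^{-1}-3R(t)$ and $\cG_\lambda=(\lambda-\sA_0-\sA_1)^{-1}$. By~(\ref{Dyson1}),
$$t=\cG_\lambda(e)-\xi\sum_x\Sigma_0(x)\,\partial_\lambda\cG_\lambda(x)+O(\xi^2).$$
Solving for $\lambda$ yields
\begin{equation}\label{linear}
E^{(1)}=\sum_x\Sigma_0(x)\frac{d}{dt_0}\big(t_0w^{|x|}\big)=\sum_x\Sigma_0(x)\,w^{|x|}\left(1+|x|\,\frac{1-w^2}{1+w^2}\right).
\end{equation}

Consider first the diagrams that involve at least three distinct lamps.
We run Step~1 with $\gamma=\{o\}$, which has no edge and can be left out of $X$.
When a third lamp appears for the first time, $X$ lies in the first link. The new link is a different one, so it meets $X$ in a short word.
At this stage, we can use~(\ref{short}) instead of~(\ref{onesided}), and we gain a factor $L^A\epsilon$.
There are at most $n$ choices for this stage.
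So these diagrams contribute at most $L^A\epsilon^2$ to $\|E^{(1)}\|$.

The other diagrams involve exactly two lamps, which are joined by a link with some label $h$.
Let $E_h$ be their contribution to~(\ref{linear}), for fixed $h$.
The derivation of~(\ref{linear}) does not use radial symmetry, so $E_h$ is also the coefficient of $\xi$ in the series $E$ associated with $\Gamma(\{h\})$.
For this group, the length count of Lemma~\ref{counting} shows that a closed word of length at most $n(h)$ has at most one component with a crossing.
The same lemma then gives
$$E_h=2n(h)w^{n(h)-1}+O(w^{n(h)}).$$
In such a diagram with $k$ steps, the gaps and the segment $[e,x]$ have total length $m\geq4|h|$, and $|x|\leq|h|+1$.
Its contribution is $\kappa_\pi t_0^{k-1}w^m$ times the last factor in~(\ref{linear}).
The diagram starts at $e$, so it is determined by its type, and the sum of $|\kappa_\pi|$ is at most $48^k$.
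Therefore
$$\big|E_h-2n(h)w^{n(h)-1}\big|\preceq2n(h)w^{n(h)-1}\sum_{j\geq1}(Cw)^j.$$
Summing over $h$, we get $\|\sum_hE_h-\mathcal N\|\leq CL^{-1}\|\mathcal N\|$.
With~(\ref{Taylor}), this proves Proposition~\ref{mainestimate}. \qed

\section{Prescribing the return probabilities}\label{Sectionprescribing}

From now on, $A$ is the integer given by Proposition~\ref{mainestimate}.
We fix $n_0\geq2000$, a multiple of 8 which is large with respect to $A$. Given $C_*$, we then take $L$ large.

\subsection{The algebraic series}
The series $\mathfrak c(x)=\big((1-4x)^{3/2}-1+6x\big)/x^2$ has positive integer coefficients, of order $4^j(j+1)^{-5/2}$.
Set $D=L^{A+1}$, $\Lambda=\lfloor L^{15/8}\rfloor$ and
$$f(s)=4DL^{7n_0/8-1}s^{n_0}\,\mathfrak c(L^2s^2),\qquad v=s-\Lambda s^3,\qquad Y(v)=1-f(s).$$
Then $Y$ is algebraic and satisfies the assumption of Lemma~\ref{examples}.
We let $E^*(t)=2(v-u)/D$ be the series given by this lemma. It is algebraic and arithmetic.
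Let $\sE(s)$ be the same series, written in the variable $s$. Thus
\begin{equation}\label{equations}
s=u+\Lambda s^3+\tfrac D2\,\sE(s).
\end{equation}
The last two terms will be positive and will absorb the difference between $u$ and $w$.

Set $\fm(s)=\sum_{k\geq0}\fm_ks^k$, with $\fm_k=(k+1)^{-3/2}(2L)^k$. With absolute implied constants,
\begin{equation}\label{propm}
\fm^2\preceq O(1)\,\fm,\qquad s\,\fm\preceq O(L^{-1})\,\fm,\qquad(\fm-1)/s\preceq O(L)\,\fm.
\end{equation}

\begin{lemma}\label{sizeE}
The series $\sE$ is odd and starts at order $n_0-1$. For odd $k\geq n_0-1$, its coefficient of order $k$ lies between $C^{-1}\epsilon\,\fm_k$ and $C\epsilon\,\fm_k$.
\end{lemma}

\begin{proof}
The same statement holds for $f'/D$, by the definition of $f$. By the definition of $u$ and $v$,
$$v-u=\frac{f'(s)}{(1-f(s))(1-3\Lambda s^2)}\cdot\frac{(1-u^2)(1-v^2)}{1+uv}.$$
In the norm associated with $\fm$, the series $f$, $\Lambda s^2$, $v$, $t$ and $u$ are all $o(1)$.
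So $\sE=\frac2Df'(1+\chi)$, where $\chi$ is even and $|\chi|\preceq o(1)\,\fm$.
We conclude by~(\ref{propm}).
\end{proof}

\begin{lemma}\label{newweight}
Let $s=w+\cdots$ be an odd series with non-negative coefficients such that $s-w\preceq2\Lambda s^3+D\,\sE(s)$.
Then $M=\fm(s)$ is a weight, for an absolute constant $C_0$.
Moreover, there are $c_1,c_2>0$, depending only on $n_0$, such that
$$c_1\epsilon M_k\leq[w^k]\,\sE(s)\leq c_2\epsilon M_k\qquad\text{for odd }k\geq n_0-1.$$
\end{lemma}

\begin{proof}
By Lemma~\ref{sizeE}, $s-w\preceq\eta\,sM$ with $\eta=C(\Lambda L^{-2}+LD\epsilon)=o(1)$.
Substituting $s$ in~(\ref{propm}) gives $M^2\preceq O(1)M$ and $wM\preceq sM\preceq O(L^{-1})M$.
Also, $s/w\preceq(1-\eta M)^{-1}\preceq2M$, so
$$\frac{M-1}w=\frac{M-1}s\cdot\frac sw\preceq O(L)M.$$
Thus $M$ is a weight.

The upper bound follows from Lemma~\ref{sizeE}.
For the lower bound, it suffices to show that the terms $\fm_js^j$ with $j<n_0-1$ contribute $o(M_k)$ to $M_k$.
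Now $w^j$ does not contribute, and $s^j-w^j\preceq j\eta\,s^jM$.
So their contribution is at most $n_0\eta\,[w^k]M^2=o(M_k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{mainlocal}}
As $E^*$ is arithmetic, the condition on $E$ is necessary by Lemma~\ref{necessary}.
Conversely, let $E$ be arithmetic.
We construct, by induction on the even integer $n\geq n_0$, a finite union of families $U$ and a weight $M$ with the following properties.
\begin{enumerate}
\item For each even $m\in[n_0,n)$, the set $U$ has $N_m$ words with $n(h)=m$, chosen by Lemma~\ref{digits}. It has no other words.
\item We have $E^*+E-E_{\Gamma(U)}=O(t^{n-1})$.
\item For each even $m\in[n_0,n)$, we have $\frac12c_1\epsilon M_{m-1}\leq2mN_m\leq2c_2\epsilon M_{m-1}$.
\end{enumerate}
For $n=n_0$, we take $U=\emptyset$ and $M=\fm(w)$.

Assume that these properties hold at $n$.
The series in (2) is arithmetic, so its coefficient of $t^{n-1}$ equals $2nN_n$ for some integer $N_n$.
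We have to show that $N_n$ is positive and of the right size.

By (1) and (3), Condition~(\ref{sparse}) holds and $\|\mathcal N\|\leq2c_2\epsilon$.
Let $t=t(w)$ be given by Proposition~\ref{mainestimate}.
Through it, we view $u$ and $s$ as odd series in $w$, and we write $s=\sum s_kw^k$ and $\nu_k=[w^k]\,\sE(s)$.
We have $\|t\|\leq C/L$, hence $\|E(t)\|\leq CL^{1-n_0}=o(\epsilon)$.
Proposition~\ref{mainestimate} then yields
\begin{equation}\label{matching}
2mN_m=\nu_{m-1}+o(1)\,\epsilon M_{m-1}\qquad\text{for even }m\in[n_0,n],
\end{equation}
uniformly in $m$ and $n$.
It also shows that $\rho=u-w=\varphi^{-1}(t)-\varphi^{-1}(\varphi(w))$ satisfies $|\rho_k|\leq CL^A\epsilon M_k$.

\medskip
We claim that for odd $k$ with $3\leq k\leq n-3$,
\begin{equation}\label{domination}
|\rho_k|\leq[w^k]\big(\Lambda s^3+\tfrac D2\sE(s)\big).
\end{equation}
By~(\ref{equations}), this implies $s_k\geq0$. We argue by induction on $k$, so we may assume that the previous coefficients of $s$ are non-negative.

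For $k<n_0-1$, we prove at the same time that $s_k\geq(\Lambda/2)^{(k-1)/2}$.
In this range, $\nu_k=0$ and
$$[w^k]\,\Lambda s^3\geq\Lambda s_{k-2}\geq2(\Lambda/2)^{(k-1)/2}.$$
On the other hand, $|\rho_k|\leq CL^{A+k-n_0/8}\leq(\Lambda/2)^{(k-1)/2}$, because $n_0>16(A+1)$.
Both assertions follow.
For $k\geq n_0-1$, Property (3) and~(\ref{matching}) give $\nu_k\geq\frac14c_1\epsilon M_k$.
As $D=L^{A+1}$, we get $\frac D2\nu_k\geq|\rho_k|$. This proves the claim.

\medskip
Let $\tilde s$ be the truncation of $s$ at order $n-3$.
By~(\ref{equations}) and~(\ref{domination}), it satisfies the assumptions of Lemma~\ref{newweight}. So $M'=\fm(\tilde s)$ is a weight.
Since $\sE$ starts at order $n_0-1$, the coefficients $\nu_k$ with $k\leq n-1$ only depend on $\tilde s$. Hence
\begin{equation}\label{sizenu}
c_1\epsilon M'_{m-1}\leq\nu_{m-1}\leq c_2\epsilon M'_{m-1}\qquad\text{for even }m\in[n_0,n].
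\end{equation}

For $m<n$, Property (3) and~(\ref{matching}) show that $2mN_m=(1+o(1))\nu_{m-1}$.
In particular, if $n>n_0$, then $M_{n-3}\leq CM'_{n-3}$.
Since $M$ and $M'$ are both weights, it follows that $M_{n-1}\leq CM'_{n-1}$.
This also holds if $n=n_0$, since then $M\preceq M'$.
By~(\ref{matching}) and~(\ref{sizenu}), we thus have $2nN_n=(1+o(1))\nu_{n-1}$ as well.
So (3) holds for the weight $M'$ and all even $m\in[n_0,n]$, with the same constants.

Finally, $(L/C_0)^{n-1}\leq M'_{n-1}\leq(C_0L)^{n-1}$ and $L^{-n/8}\leq\epsilon\leq1$. Therefore
$$L^{4n/5}\leq N_n\leq L^{6n/5}.$$
We add to $U$ the $N_n$ words provided by Lemma~\ref{digits}.
By Lemma~\ref{counting} and by parity, (2) now holds at $n+2$. This completes the induction.

\medskip
Let $U_\infty$ be the union of all the sets $U$.
A word is trivial in $\Gamma(U_\infty)$ if and only if it is trivial at some finite stage, so $E_{\Gamma(U_\infty)}=E^*+E$.
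This marked group is even and torsion-free, it contains $\Z^2$, and its rank depends only on $L$.
This proves Theorem~\ref{mainlocal}. \qed

\end{document}
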